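\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bartheta}{\bar{\vartheta}}
\newcommand{\chic}{\chi_{C^*}}
\newcommand{\omc}{\omega_{C^*}}
\newcommand{\carrow}{\xrightarrow{C^*}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Lov\'asz and Hedetniemi within two colors]{The Lov\'asz Number
Determines the $C^*$-Chromatic Number within Two Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $C^*$-chromatic number $(\chic)$, the version of quantum
chromatic number in which measurements may act on a Hilbert space of any
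dimension. This parameter is uncomputable, and it is bounded below by the
Lov\'asz $\vartheta$-function of the complement $(\bartheta)$. We prove that
$\chic(G)\le\lceil\bartheta(G)\rceil+2$ for every graph $G$, and that the
constant $2$ is best possible. It follows that Hedetniemi's conjecture holds
for $\chic$ with an error of at most two colors. An error of one is known to
occur, and for the ordinary chromatic number the error is unbounded. The same
construction shows that the $C^*$ analog of Shannon capacity is exactly the
Lov\'asz number.
\end{abstract}

\maketitle

\section{Introduction}

An $n$-coloring of a graph is a homomorphism to $K_n$, and many relaxations of
the chromatic number arise when $K_n$ is replaced by a target whose vertices
are vectors or operators. Three of them appear in this paper:
\begin{itemize}
\item Strict vector chromatic number $(\bartheta)$
\item Quantum chromatic number $(\chi_q)$
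\item $C^*$-chromatic number $(\chic)$
\end{itemize}
The first is the Lov\'asz number of the complement, and is the value of a
semidefinite program. For the other two, each vertex receives a projective
measurement with $n$ outcomes, and the projectors of the same outcome at
adjacent vertices must be orthogonal. For $\chi_q$ these projectors act on a
finite dimensional space. For $\chic$, introduced by Ortiz and
Paulsen~\cite{OP}, the dimension is unrestricted. We have
\[\bartheta(G)\le\chic(G)\le\chi_q(G)\le\chi(G).\]
By results of Slofstra~\cite{Slofstra} and Harris~\cite{Harris}, no algorithm
computes $\chic$; see also~\cite{KN}.

Hedetniemi conjectured that $\chi(G\times H)=\min\{\chi(G),\chi(H)\}$, where
$\times$ is the categorical product. Godsil, Roberson, \v{S}\'amal, and
Severini~\cite{GRSS} proved this identity for $\bartheta$, and conjectured it
for the vector chromatic number and for $\chi_q$. The vector case was proved
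in~\cite{GRRSV}. For parameters that count colors, the later results have been
negative. Shitov~\cite{Shitov} disproved Hedetniemi's conjecture, and
Raanes~\cite{Raanes} showed that $\chi(G\times H)$ can stay bounded while
$\chi(G)$ and $\chi(H)$ both tend to infinity. Zeiss~\cite{Zeiss} disproved
the quantum conjecture with a pair of graphs satisfying
\begin{equation}\label{eq:zeiss}
\chi(G\times H)\le1538<1539\le\min\{\chic(G),\chic(H)\}.
\end{equation}
So the identity fails for $\chi_q$, for $\chic$, and for every variant between
them. This leaves the question of how badly it fails.

We answer this question for $\chic$, up to a single color. Our main theorem is
that
\[\lceil\bartheta(G)\rceil\le\chic(G)\le\lceil\bartheta(G)\rceil+2\]
for every graph $G$. Together with the theorem of~\cite{GRSS}, it gives
\[\chic(G\times H)\ge\min\{\chic(G),\chic(H)\}-2.\]
As far as we know, no upper bound on $\chic$ in terms of $\bartheta$ was
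previously available, and it was not known whether $\chic(G\times H)$ must grow
with its values on the factors. Our colorings are infinite dimensional, and we
do not settle the corresponding question for $\chi_q$.

Two earlier results are close in spirit. Cubitt et al.~\cite{Cubitt} showed
that $\bartheta$ decides exactly the relaxation of quantum homomorphism in
which projectors are replaced by vectors. Helton, Meyer, Paulsen, and
Satriano~\cite{HMPS} showed that every graph is $4$-colorable if projectors are
replaced by idempotents in an algebra with no positivity. We show that vector
solutions can be completed to genuine measurements at the cost of two colors.
To do so we use the Coxeter functors of Kruglyak, Rabanovich, and
Samo\u{\i}lenko~\cite{KRS} for sums of projectors, together with a variant of
the full Fock space.

Sections~\ref{sec:prelim} to~\ref{sec:quantum} fix notation and give the
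background on vector and quantum colorings. Section~\ref{sec:frames} describes
the tight frames used in the construction. In Section~\ref{sec:main} we prove
the main theorem and apply it to Hedetniemi's conjecture. In
Section~\ref{sec:sharp} we exhibit graphs that need both extra colors.
Section~\ref{sec:capacity} extends the construction to targets other than
complete graphs, and shows that the $C^*$ analog of Shannon capacity equals the
Lov\'asz number.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite, simple, and have at least one vertex. We write $x\sim y$ for
adjacency, so that $x\not\sim y$ includes the case $x=y$. We write $G\to H$ if
there is a homomorphism from $G$ to $H$.

We use two products, both with vertex set $V(G)\times V(H)$. In the
\emph{categorical product} $G\times H$, two pairs are adjacent when they are
adjacent in both coordinates. In the \emph{disjunctive product} $G*H$, they are
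adjacent when they are adjacent in at least one coordinate. We let $G^{*m}$ be
the $m$-th disjunctive power, with $G^{*0}=K_1$. Note that $G\times H$ has a
homomorphism to each factor, and that $K_m*K_n=K_{mn}$.

Hilbert spaces are complex, and a \emph{projector} is an orthogonal projector.
A \emph{measurement} is a finite family of projectors that sum to $I$. Their
ranges are then mutually orthogonal. For self-adjoint operators, $A\preceq B$
means that $B-A$ is positive semidefinite.

\section{Strict Vector Colorings}\label{sec:vector}

For real $k>1$, a \emph{strict vector $k$-coloring} of $G$ assigns real unit
vectors $v_x$ to the vertices so that
$\langle v_x,v_y\rangle=-1/(k-1)$ whenever $x\sim y$. If $G$ has an edge, then
$\bartheta(G)$ is the least $k$ for which such a coloring exists, and
$\bartheta(G)\ge2$. Otherwise we put $\bartheta(G)=1$. This parameter is the
Lov\'asz number of the complement of $G$~\cite{KMS,Lovasz}, and
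$\bartheta(K_n)=n$. We will need its values on our two products.

\begin{theorem}\label{thm:products}
For graphs $G$ and $H$,
\[\bartheta(G\times H)=\min\{\bartheta(G),\bartheta(H)\}
\quad\text{and}\quad
\bartheta(G*H)=\bartheta(G)\bartheta(H).\]
\end{theorem}

The first identity is from~\cite{GRSS}, and the second is from~\cite{Lovasz}.
The next lemma is a slight extension of one in~\cite{GRSS}.

\begin{lemma}\label{lem:lambda}
Suppose that $k>1$ and $\bartheta(G)\le k$. There is a finite dimensional space
$W$ such that, for every $\lambda\in[-1/(k-1),1]$, there are unit vectors
$v^\lambda_x\in W$ with $\langle v^\lambda_x,v^\lambda_y\rangle=\lambda$
whenever $x\sim y$.
\end{lemma}
\begin{proof}
We may assume that $G$ has an edge. Let $(v_x)$ be an optimal strict vector
coloring, with inner product $-t$ on edges, so that $t\ge1/(k-1)$. Let $c$ be a
unit vector orthogonal to every $v_x$. The number $\gamma=(1-\lambda)/(1+t)$
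lies in $[0,1]$, and we take
$v^\lambda_x=\sqrt{1-\gamma}\,c+\sqrt{\gamma}\,v_x$.
\end{proof}

In Section~\ref{sec:capacity} we also use the dual description of $\bartheta$,
in the following form due to Lov\'asz~\cite{Lovasz}.

\begin{lemma}\label{lem:dual}
For every graph $H$ there is a real positive semidefinite matrix $B$, indexed
by $V(H)$, whose largest eigenvalue is at least $\bartheta(H)$ and which
satisfies $(B-I)_{hh'}=0$ whenever $h\not\sim h'$.
\end{lemma}
\begin{proof}
The dual semidefinite program gives a positive semidefinite matrix of trace one
whose entries sum to $\bartheta(H)$ and vanish at distinct nonadjacent
vertices. Write it as the Gram matrix of vectors $p_hb_h$, where $p_h\ge0$ and
$b_h$ is a unit vector. If $p_h=0$, choose $b_h$ orthogonal to all the others.
Let $B$ be the Gram matrix of the $b_h$. Then $p$ is a unit vector and
$p^TBp=\bartheta(H)$.
\end{proof}

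\section{Quantum Colorings}\label{sec:quantum}

The following is the definition of quantum homomorphism given by Man\v{c}inska
and Roberson~\cite{MR}, with the restriction on dimension removed as
in~\cite{OP}.

\begin{definition}
A \emph{$C^*$-homomorphism} from $G$ to $F$ consists of a nonzero Hilbert space
$\cH$ and, for each $x\in V(G)$, a measurement $(P^f_x)_{f\in V(F)}$ on $\cH$,
such that
\[P^f_xP^{f'}_y=0\quad\text{whenever }x\sim y\text{ and }f\not\sim f'.\]
If one exists we write $G\carrow F$. The \emph{$C^*$-chromatic number}
$\chic(G)$ is the least $n$ with $G\carrow K_n$.
\end{definition}

It is equivalent to ask for such projectors in some nonzero unital
$C^*$-algebra, which explains the name. Requiring $\cH$ to be finite
dimensional gives $\chi_q$. Requiring the algebra to have a tracial state gives
the commuting operator chromatic number~\cite{PSSTW}. Without a trace, a
$C^*$-coloring need not give a strategy for the two-player coloring game. It
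describes instead a single system that is measured repeatedly, and that always
answers consecutive queries consistently with a proper coloring.

A $C^*$-homomorphism can be composed with an ordinary homomorphism on either
side, by pulling back measurements or by adding the projectors in each fiber.
In particular, $G\to H$ implies $\chic(G)\le\chic(H)$. The next lemma is
known~\cite{Cubitt,OP}, and we include its short proof.

\begin{lemma}\label{lem:monotone}
If $G\carrow F$, then $\bartheta(G)\le\bartheta(F)$. In particular,
$\bartheta(G)\le\chic(G)$.
\end{lemma}
\begin{proof}
For $x\sim y$ we have $\sum_{f\sim f'}P^f_xP^{f'}_y=I$. So if $F$ has no edges,
neither does $G$. Otherwise, let $(v_f)$ be a strict vector coloring of $F$
with inner product $-t$ on edges, and let $\phi\in\cH$ be a unit vector. Then
$w_x=\sum_fP^f_x\phi\otimes v_f$ is a unit vector, and for $x\sim y$,
\[\langle w_x,w_y\rangle
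=-t\sum_{f\sim f'}\langle\phi,P^f_xP^{f'}_y\phi\rangle=-t.\]
Regarded as real vectors, the $w_x$ form a strict vector coloring of $G$.
\end{proof}

\section{Tight Frames}\label{sec:frames}

Throughout this section we fix an integer $n\ge4$.

\begin{definition}
A \emph{frame of weight $\kappa$} is a finite dimensional Hilbert space $X$
together with projectors $Q^1,\dots,Q^n$ on $X$ such that $\sum_sQ^s=\kappa I$.
The \emph{trivial frame} has $X=\mathbb{C}$ and $Q^s=I$ for all $s$, and has
weight $n$.
\end{definition}

The next lemma takes the Naimark complement of a frame and then replaces each
projector by its orthogonal complement. This is the Coxeter functor
of~\cite{KRS}. We record how the new frame sits next to the old one.

\begin{lemma}\label{lem:frame}
Let $(X,Q)$ be a frame of weight $\kappa>1$. There are a frame $(X',Q')$ of
weight $n-\kappa/(\kappa-1)$ and a measurement $(\Pi^s)_{s=1}^n$ on
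$N=X\oplus X'$ with the following properties. If $E$ is the projector of $N$
onto $X$, then for each $s$,
\begin{enumerate}
\item $\Pi^sE\Pi^s=\kappa^{-1}\Pi^s$;
\item $E$ maps $\ran\Pi^s$ into $\ran Q^s$;
\item $I-E$ maps $\ran\Pi^s$ into $\ker Q'^s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be the external direct sum $\bigoplus_s\ran Q^s$, and let $\Pi^s$ be
its coordinate projectors. The map $\iota:X\to N$ given by
$\iota u=\kappa^{-1/2}(Q^su)_s$ is an isometry, and its adjoint is
$\iota^*(u_s)_s=\kappa^{-1/2}\sum_su_s$. Identify $X$ with its image, and let
$X'$ be the orthogonal complement. Then $E=\iota\iota^*$, which gives (1)
and~(2).

By (1), we have $\Pi^s(I-E)\Pi^s=\frac{\kappa-1}{\kappa}\Pi^s$. So
$(I-E)\Pi^s$ is a multiple of a partial isometry, and
\[Z^s=\frac{\kappa}{\kappa-1}(I-E)\Pi^s(I-E)\]
is the projector onto its range. On $X'$ we have
$\sum_sZ^s=\frac{\kappa}{\kappa-1}I$. The projectors $Q'^s=I-Z^s$ on $X'$
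therefore form a frame of the stated weight, and (3) holds.
\end{proof}

We call $(X',Q')$ the \emph{successor} of $(X,Q)$. The larger fixed point of
the map on weights is
\[\kappa_n=\frac{n+\sqrt{n^2-4n}}{2}.\]
We have $\kappa_n\ge2$ and $\kappa_n=n-\kappa_n/(\kappa_n-1)$, and hence
\begin{equation}\label{eq:kappa}
n-2\le\kappa_n<n-1.
\end{equation}
Since $n-\kappa/(\kappa-1)$ increases with $\kappa$, we obtain the following.

\begin{lemma}\label{lem:weight}
If a frame has weight at least $\kappa_n$, then so does its successor.\qed
\end{lemma}

\section{$C^*$-Chromatic Number}\label{sec:main}

A strict vector coloring lets us color one vector of a Hilbert space. We write
it as a sum of orthogonal pieces, one for each color, using new directions that
depend on the vertex. These new directions must then be colored too, and so on.
The next lemma organizes this process. We state it for a rooted tree and an
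arbitrary target, although for colorings the tree will be a path.

Let $T$ be a rooted tree, possibly infinite, in which each node has finitely
many children. Suppose that each node $\nu$ carries a finite dimensional
Hilbert space $X_\nu$, which is nonzero at the root, and that each other node
$\mu$ also carries a real number $\lambda_\mu$. Put
\[N_\nu=X_\nu\oplus\bigoplus_{\mu\text{ a child of }\nu}X_\mu.\]
Let $D_\nu$ be the operator on $N_\nu$ that acts as $I$ on $X_\nu$ and as
$\lambda_\mu I$ on each $X_\mu$.

\begin{lemma}\label{lem:glue}
Let $F$ be a graph, let $k>1$, and suppose that every $\lambda_\mu$ lies in
$[-1/(k-1),1]$. Suppose that each $N_\nu$ carries a measurement
$(\Pi^f_\nu)_{f\in V(F)}$, and that the following hold whenever $f\not\sim f'$:
\begin{enumerate}
\item[(a)] $\Pi^f_\nu D_\nu\Pi^{f'}_\nu=0$ for every node $\nu$;
\item[(b)] if $\mu$ is a child of $\nu$, then the $X_\mu$-component of any
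vector in $\ran\Pi^f_\nu$ is orthogonal to the $X_\mu$-component of any vector
in $\ran\Pi^{f'}_\mu$.
\end{enumerate}
Then $G\carrow F$ for every graph $G$ with $\bartheta(G)\le k$.
\end{lemma}
\begin{proof}
Take $W$ and the vectors $v_x^\lambda$ from Lemma~\ref{lem:lambda}, complexify
$W$, and write $v^\mu_x$ for $v_x^{\lambda_\mu}$. For a node $\nu$ at depth
$d$, let $W_\nu=W^{\otimes d}$. Our Hilbert space is
\[\cH=\bigoplus_\nu X_\nu\otimes W_\nu.\]
For $x\in V(G)$, define an isometry $U_{\nu,x}:N_\nu\otimes W_\nu\to\cH$ as
follows. It is the identity on $X_\nu\otimes W_\nu$. For a child $\mu$ of
$\nu$, and for $u\in X_\mu$ and $w\in W_\nu$, it is given by
\[U_{\nu,x}(u\otimes w)=u\otimes(w\otimes v^\mu_x)\in X_\mu\otimes W_\mu.\]
Next define subspaces $S_{\nu,x}\subseteq W_\nu$ recursively. At the root,
$S_{\nu,x}=W_\nu=\mathbb{C}$. For a child $\mu$ of $\nu$, let $S_{\mu,x}$ be
the orthogonal complement of $S_{\nu,x}\otimes v^\mu_x$ in $W_\mu$. Then
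\[U_{\nu,x}(N_\nu\otimes S_{\nu,x})
=(X_\nu\otimes S_{\nu,x})\oplus
\bigoplus_{\mu\text{ a child of }\nu}(X_\mu\otimes S_{\mu,x}^\perp).\]
For fixed $x$, these subspaces form an orthogonal decomposition of $\cH$ as
$\nu$ varies. So if $P^f_x$ denotes the projector onto
\[\bigoplus_\nu U_{\nu,x}\bigl(\ran\Pi^f_\nu\otimes S_{\nu,x}\bigr),\]
then $(P^f_x)_f$ is a measurement on $\cH$.

Now let $x\sim y$ and $f\not\sim f'$. It suffices to show that
\[\xi=U_{\nu,x}(u\otimes w)\quad\text{and}\quad
\xi'=U_{\nu',y}(u'\otimes w')\]
are orthogonal for all $u\in\ran\Pi^f_\nu$, $u'\in\ran\Pi^{f'}_{\nu'}$,
$w\in W_\nu$, and $w'\in W_{\nu'}$.

If $\nu=\nu'$, then $\langle v^\mu_x,v^\mu_y\rangle=\lambda_\mu$ for each child
$\mu$, and so
\[\langle\xi,\xi'\rangle=\langle u,D_\nu u'\rangle\langle w,w'\rangle=0\]
by (a). If $\nu'=\mu$ is a child of $\nu$, then $\xi$ and $\xi'$ share only the
summand $X_\mu\otimes W_\mu$. Writing $u_\mu$ and $u'_\mu$ for the
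$X_\mu$-components, we get
\[\langle\xi,\xi'\rangle
=\langle u_\mu,u'_\mu\rangle\langle w\otimes v^\mu_x,w'\rangle=0\]
by (b). The case in which $\nu$ is a child of $\nu'$ is symmetric. In all other
cases $\xi$ and $\xi'$ share no summand. Therefore $P^f_xP^{f'}_y=0$.
\end{proof}

Applying this to a sequence of successive frames gives our main theorem.

\begin{theorem}\label{thm:main}
If $n\ge4$ and $\bartheta(G)\le\kappa_n$, then $\chic(G)\le n$. Consequently,
every graph $G$ satisfies
\[\lceil\bartheta(G)\rceil\le\chic(G)\le\lceil\bartheta(G)\rceil+2.\]
\end{theorem}
\begin{proof}
Let $(X_0,Q_0)$ be the trivial frame, and let $(X_{l+1},Q_{l+1})$ be the
successor of $(X_l,Q_l)$. By Lemma~\ref{lem:weight}, the weight $k_l$ of
$(X_l,Q_l)$ is at least $\kappa_n$ for every $l$.

We apply Lemma~\ref{lem:glue} with $F=K_n$, with $k=\kappa_n$, and with the
path $0,1,2,\dots$ as the tree. On $N_l=X_l\oplus X_{l+1}$ we use the
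measurement $(\Pi^s_l)_s$ of Lemma~\ref{lem:frame}, and we set
\[\lambda_{l+1}=-\frac{1}{k_l-1}\ge-\frac{1}{\kappa_n-1}.\]
In $K_n$, the relation $s\not\sim s'$ means that $s=s'$. By
Lemma~\ref{lem:frame}(1),
\[\Pi^s_lD_l\Pi^s_l
=\Bigl(\frac1{k_l}+\lambda_{l+1}\frac{k_l-1}{k_l}\Bigr)\Pi^s_l=0,\]
which is condition (a). By Lemma~\ref{lem:frame}(3), vectors in $\ran\Pi^s_l$
have their $X_{l+1}$-components in $\ker Q^s_{l+1}$. By
Lemma~\ref{lem:frame}(2), vectors in $\ran\Pi^s_{l+1}$ have theirs in
$\ran Q^s_{l+1}$. This is condition (b), and so $G\carrow K_n$.

In the displayed inequalities, the lower bound is Lemma~\ref{lem:monotone}. The
upper bound is trivial if $G$ has no edges. Otherwise
$n=\lceil\bartheta(G)\rceil+2$ is at least $4$, and
$\bartheta(G)\le n-2\le\kappa_n$ by~\eqref{eq:kappa}.
\end{proof}

For $k\ge2$, the condition $k\le\kappa_n$ is equivalent to $n\ge k^2/(k-1)$. So
for a graph with an edge the theorem can be restated as
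\begin{equation}\label{eq:refined}
\chic(G)\le\Bigl\lceil\bartheta(G)+1+\frac{1}{\bartheta(G)-1}\Bigr\rceil.
\end{equation}
We can now prove Hedetniemi's conjecture for $\chic$ up to an additive
constant. The constant does not depend on the number of factors.

\begin{theorem}\label{thm:hed}
For graphs $G_1,\dots,G_r$,
\[\min_i\chic(G_i)-2\le\chic(G_1\times\dots\times G_r)\le\min_i\chic(G_i).\]
\end{theorem}
\begin{proof}
The upper bound holds because the product has a homomorphism to each factor.
Let $c=\chic(G_1\times\dots\times G_r)$. By Theorem~\ref{thm:products} and
Lemma~\ref{lem:monotone},
\[\min_i\bartheta(G_i)=\bartheta(G_1\times\dots\times G_r)\le c.\]
Hence $\chic(G_i)\le c+2$ for some $i$, by Theorem~\ref{thm:main}.
\end{proof}

By~\eqref{eq:zeiss}, the constant $2$ cannot be replaced by $0$. Since
$\chic\le\chi_q\le\chi$, the theorem also applies to products that are colored
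classically or in finite dimension: if $G\times H$ has such a coloring with $c$
colors, then $G$ or $H$ has a $C^*$-coloring with $c+2$ colors. In particular,
in each of Raanes's pairs one of the factors has bounded $C^*$-chromatic
number.

Although $\chic$ is uncomputable, it can be closely approximated.

\begin{corollary}
There is a polynomial time algorithm which, given $G$, finds an integer $n$
with $\chic(G)\le n\le\chic(G)+2$.
\end{corollary}
\begin{proof}
If $G$ is bipartite, output $2$. Otherwise $\bartheta(G)>2$, so $c=\chic(G)$ is
at least $3$. Use semidefinite programming to find a rational $k$ with
$\bartheta(G)\le k\le\bartheta(G)+1/2$, and output
$n=\lceil k+1+1/(k-1)\rceil$. The expression being rounded increases with $k$
for $k\ge2$. So $n\ge c$ by~\eqref{eq:refined}, and $n\le c+2$ because
$k\le c+1/2$.
\end{proof}

\section{Graphs Requiring Two Extra Colors}\label{sec:sharp}

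In the construction above, the new directions used for a color cannot receive
that color at the next level. These directions are also linearly dependent,
since the pieces must sum to the vector being colored. The first fact costs one
color, and the second costs slightly more. We now show that for suitable graphs
no construction avoids these costs.

\begin{theorem}\label{thm:sharp}
For every integer $k\ge7$ there is a graph $G$ with $\bartheta(G)=k$ and
$\chic(G)=k+2$.
\end{theorem}
\begin{proof}
Put $m=k-1$ and $n=k+1$, and let $\Omega=\{\pm1,\dots,\pm L\}$. Let $G_L$ be
the graph on $\Omega^m$ in which $y\sim y'$ if there is exactly one $j$ with
$|y_j|=|y'_j|$, and $y'_j=-y_j$ for this $j$. If the vectors $e_{j,i}$ are
orthonormal, then
\[v_y=\frac{1}{\sqrt m}\sum_{j=1}^m\sgn(y_j)\,e_{j,|y_j|}\]
is a strict vector $k$-coloring of $G_L$. We will show that $\chic(G_L)>n$ for
some $L$. By Theorem~\ref{thm:main}, the disjoint union of $G_L$ and $K_k$ then
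has the required values.

Suppose instead that every $G_L$ has a $C^*$-coloring $(P^a(y))$ with $n$
colors. Below, $o(1)$ denotes a number or an operator whose norm is bounded by
a function of $k$ and $L$ that tends to zero as $L\to\infty$. All expectations
are over uniform choices.

Fix a color $a$, and omit it from the notation for now. Let $M=\E P(y)$. Let
$M_j(\omega)$ be the expectation of $P(y)$ given $y_j=\omega$, and let
$M_{jl}(\omega,\omega')$ be its expectation given $y_j=\omega$ and
$y_l=\omega'$. The terms of degree one and two in the Efron--Stein
decomposition of $P$ are the self-adjoint operators
\begin{align*}
A_j(\omega)&=M_j(\omega)-M,\\
B_{jl}(\omega,\omega')&=M_{jl}(\omega,\omega')-M_j(\omega)-M_l(\omega')+M.
\end{align*}
Each has mean zero in each of its arguments. For any $\phi\in\cH$, the
functions $M\phi$, $A_j(y_j)\phi$, and $B_{jl}(y_j,y_l)\phi$ with $j<l$ are the
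projections of $y\mapsto P(y)\phi$ onto mutually orthogonal subspaces of
$L^2(\Omega^m;\cH)$. Since $\E P(y)^2=M$, Bessel's inequality gives
\begin{equation}\label{eq:bessel}
M\succeq M^2+\sum_j\E A_j^2+\sum_{j<l}\E B_{jl}^2.
\end{equation}

Given $y$, a random $y'$ with $y'_j=-y_j$ is adjacent to $y$ with probability
at least $1-m/L$. The same is true if we also prescribe $y'_l=\omega$, where
$l\ne j$ and $|\omega|\ne|y_l|$. Therefore
\begin{equation}\label{eq:orth}
P(y)M_j(-y_j)=o(1)\quad\text{and}\quad P(y)M_{jl}(-y_j,\omega)=o(1),
\end{equation}
the second provided that $|\omega|\ne|y_l|$. Averaging the first relation over
$y$ gives $M^2+\E A_j(\omega)A_j(-\omega)=o(1)$. Since
$\E(A_j(\omega)+A_j(-\omega))^2\succeq0$, it follows that
\begin{equation}\label{eq:linear}
\E A_j^2\succeq M^2+o(1).
\end{equation}
Substituting this into~\eqref{eq:bessel}, we obtain
\begin{equation}\label{eq:slack}
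\sum_{j<l}\E B_{jl}^2\preceq M-kM^2+o(1).
\end{equation}
The left side is positive semidefinite, and so $kM\preceq I+o(1)$.

Now subtract the two relations in~\eqref{eq:orth} and average over $j\ne l$.
For $|\omega|\ne|y_l|$ this gives
\[P(y)A_l(\omega)=-\frac{1}{m-1}P(y)\sum_{j\ne l}B_{jl}(-y_j,\omega)+o(1).\]
Apply both sides to a unit vector $\phi$, and average the squared norms over
independent $y$ and $\omega$. The excluded pairs have probability $1/L$ and
contribute $o(1)$. For fixed $\omega$, the vectors $B_{jl}(-y_j,\omega)\phi$
with $j\ne l$ are independent and have mean zero. Hence
\[\E\langle A_l\phi,MA_l\phi\rangle
\le\frac{1}{(m-1)^2}\sum_{j\ne l}\E\|B_{jl}\phi\|^2+o(1).\]
Summing over $l$ counts each pair twice, so~\eqref{eq:slack} yields
\begin{equation}\label{eq:forbid}
\sum_l\E\langle A_l\phi,MA_l\phi\rangle
\le\frac{2}{(m-1)^2}\langle\phi,(M-kM^2)\phi\rangle+o(1).
\end{equation}

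We now restore the colors, keeping $\phi$ fixed. Let
$\xi^a=(A^a_l(\cdot)\phi)_l$, viewed as a vector in
$\bigoplus_{l=1}^mL^2(\Omega;\cH)$, on which operators of $\cH$ act pointwise.
We have $\|\xi^a\|\le1$ by~\eqref{eq:bessel}. Since $\sum_aP^a(y)=I$, we also
have $\sum_aM^a=I$ and $\sum_a\xi^a=0$. In particular
$\sum_a\|M^a\phi\|^2\ge1/n$. Define
\[S=\sum_a\|\xi^a\|^2\quad\text{and}\quad
R=k\sum_a\langle\xi^a,M^a\xi^a\rangle.\]
By~\eqref{eq:linear} and~\eqref{eq:forbid}, and because $1-k/n=1/n$,
\begin{equation}\label{eq:SR}
S\ge\frac mn+o(1)\quad\text{and}\quad R\le\frac{2k}{(m-1)^2\,n}+o(1).
\end{equation}

The operators $Y^a=I-kM^a$ are positive semidefinite up to $o(1)$, and they sum
to $(n-k)I=I$. Since $\xi^b=-\sum_{a\ne b}\xi^a$, the Cauchy--Schwarz
inequality gives
\[\langle\xi^b,Y^b\xi^b\rangle
\le(n-1)\sum_{a\ne b}\langle\xi^a,Y^b\xi^a\rangle+o(1).\]
Summing over $b$ and using $\sum_{b\ne a}Y^b=kM^a$, we get
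$S-R\le(n-1)R+o(1)$, that is, $S\le nR+o(1)$. Letting $L\to\infty$
in~\eqref{eq:SR}, we conclude that
\[\frac{k-1}{k+1}\le\frac{2k}{(k-2)^2}.\]
For $k\ge7$ the left side is at least $3/4$ and the right side is at most
$14/25$, a contradiction.
\end{proof}

\section{Shannon Capacity}\label{sec:capacity}

The converse of Lemma~\ref{lem:monotone} fails for general targets. We show
here that it nearly holds once the target has been multiplied by a complete
graph. Taking $H=K_1$ recovers Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:general}
For graphs $G$ and $H$ and every integer $n\ge4$,
\[\bartheta(G)\le\kappa_n\bartheta(H)
\ \Longrightarrow\ G\carrow K_n*H
\ \Longrightarrow\ \bartheta(G)\le n\,\bartheta(H).\]
\end{theorem}
\begin{proof}
The second implication follows from Lemma~\ref{lem:monotone} and
Theorem~\ref{thm:products}. For the first, let $B$ be the matrix of
Lemma~\ref{lem:dual}. Let $b_1,\dots,b_r$ be an orthonormal basis of
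eigenvectors, with eigenvalues $\beta_1\ge\dots\ge\beta_r\ge0$, so that
$\beta_1\ge\bartheta(H)$. We apply Lemma~\ref{lem:glue} with $F=K_n*H$ and
$k=\kappa_n\bartheta(H)$. Each node of the tree will have $r$ children, and its
space will carry a frame of weight at least $\kappa_n$. The root carries the
trivial frame.

Suppose that $\nu$ carries the frame $(X,Q)$ of weight $\kappa$. Take
$N=X\oplus X'$, $E$, and $\Pi^s$ from Lemma~\ref{lem:frame}, and put
\[N_\nu=N\otimes\mathbb{C}^{V(H)}
=(X\otimes b_1)\oplus(X'\otimes b_1)\oplus\bigoplus_{i=2}^r(N\otimes b_i).\]
We identify the first summand with $X_\nu$, and the others with the spaces of
the $r$ children. The first child carries the successor frame $(X',Q')$. Each
remaining child carries the frame $(N,(I-\Pi^s)_s)$, of weight $n-1$. These
weights are at least $\kappa_n$, by Lemma~\ref{lem:weight}
and~\eqref{eq:kappa}.

Let $\alpha=1/(\kappa\beta_1-1)$, and give the children the numbers
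\[\lambda_1=-\alpha,\qquad\lambda_i=\alpha(\beta_i-1)\quad(2\le i\le r).\]
They lie in $[-\alpha,1]$, and $\alpha\le1/(k-1)$ because $\kappa\beta_1\ge k$.
The measurement on $N_\nu$ is $\Pi^{(s,h)}_\nu=\Pi^s\otimes e_he_h^*$, where
the $e_h$ form the standard basis of $\mathbb{C}^{V(H)}$.

In $K_n*H$, the relation $(s,h)\not\sim(s',h')$ means that $s=s'$ and
$h\not\sim h'$. We have
\[D_\nu=\bigl(E-\alpha(I-E)\bigr)\otimes b_1b_1^*
+\sum_{i=2}^r\lambda_i\,I\otimes b_ib_i^*.\]
By the choice of $\alpha$, we have
$(1-\alpha(\kappa-1))/\kappa=\alpha(\beta_1-1)$. So Lemma~\ref{lem:frame}(1)
gives
\[(\Pi^s\otimes I)D_\nu(\Pi^s\otimes I)=\Pi^s\otimes\alpha(B-I).\]
Since $(B-I)_{hh'}=0$ when $h\not\sim h'$, condition (a) holds.

Finally, let $\mu$ be a child of $\nu$, with frame $(X_\mu,Q_\mu)$. Vectors in
$\ran\Pi^{(s,h)}_\nu$ have their $X_\mu$-components in $\ker Q^s_\mu$. For the
first child this is Lemma~\ref{lem:frame}(3), and for the others it holds
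because $\ker(I-\Pi^s)=\ran\Pi^s$. Vectors in $\ran\Pi^{(s,h')}_\mu$ have their
$X_\mu$-components in $\ran Q^s_\mu$, by Lemma~\ref{lem:frame}(2). Thus
condition (b) holds as well.
\end{proof}

Let $\omc(H)$ be the largest $m$ with $K_m\carrow H$. With the ordinary clique
number in place of $\omc$, the limit below is the Shannon capacity of the
complement of $H$. That capacity can be smaller than the Lov\'asz
bound~\cite{Haemers}, and it does not satisfy Hedetniemi's
identity~\cite{Zeiss2}.

\begin{corollary}\label{cor:capacity}
For every graph $H$,
\[\lim_{m\to\infty}\omc(H^{*m})^{1/m}=\bartheta(H).\]
In particular, the value of this limit on a categorical product is the minimum
of its values on the factors.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:monotone} and Theorem~\ref{thm:products}, we have
$\omc(H^{*m})\le\bartheta(H)^m$. This settles the case in which $H$ has no
edges. Otherwise $K_4=K_2*K_2\to H^{*2}$, so $K_4*H^{*(m-2)}\to H^{*m}$ for
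$m\ge2$. Since $\kappa_4=2$, Theorem~\ref{thm:general} gives
\[\omc(H^{*m})\ge\bigl\lfloor2\,\bartheta(H)^{m-2}\bigr\rfloor.\]
Taking roots proves the first claim, and the second follows from
Theorem~\ref{thm:products}.
\end{proof}

Theorem~\ref{thm:main} shows in the same way that $\chic(H^{*m})^{1/m}$ tends
to $\bartheta(H)$. So the $C^*$ clique number and the $C^*$-chromatic number of
every graph have the same growth rate, and it is the Lov\'asz bound. Duan and
Winter~\cite{DW} gave a different operational meaning to this bound, using
no-signalling correlations.

\section{Concluding Remarks}

We have shown that $\chic$ always equals $\lceil\bartheta\rceil$,
$\lceil\bartheta\rceil+1$, or $\lceil\bartheta\rceil+2$, and that the last value
occurs. As a result, the $\chic$ version of Hedetniemi's conjecture is wrong by
at most two colors, and the corresponding version for capacity is true.

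It is natural to ask whether Theorem~\ref{thm:main} has an analog for $\chi_q$.
It does not, because finite dimensional colorings obey a dimension count.
Suppose that subspaces $U_1,\dots,U_5$ of a $d$-dimensional space are
orthogonal along the edges of a pentagon. Then $U_1+U_3$ is orthogonal to
$U_2$, and $U_1\cap U_3$ is orthogonal to $U_4\oplus U_5$. Hence
$\sum_i\dim U_i\le2d$. By induction on $m$, the dimensions of the subspaces
that one color assigns to the vertices of $C_5^{*m}$ sum to at most $2^md$.
Therefore
\[\chi_q(C_5^{*m})\ge(5/2)^m,\qquad\text{while}\qquad
\chic(C_5^{*m})\le\lceil5^{m/2}\rceil+2.\]
The first inequality is the projective rank bound of~\cite{Cubitt,MR}.

We do not know whether $\chi_q(G\times H)$ must tend to infinity with
$\min\{\chi_q(G),\chi_q(H)\}$. Theorem~\ref{thm:hed} does restrict how a
negative answer could be proved. The lower bounds in~\eqref{eq:zeiss} are valid
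in every $C^*$-algebra, and no argument with that property can produce a gap of
three. A larger gap for $\chi_q$ must rely on finite dimension or on a trace.

Two questions remain for $\chic$ itself. The first is whether the constant in
Theorem~\ref{thm:hed} is $1$ or $2$. If $\chic(G\times H)=c\ge3$ and the gap is
$2$, then $\bartheta(G\times H)$ lies in $(\kappa_{c+1},c]$, an interval of
length at most $1/(c-2)$. The second is whether $\kappa_n$ is the exact
threshold in Theorem~\ref{thm:main}. For $n\ge8$, Theorem~\ref{thm:sharp} shows
that the threshold is at most $n-1$, while $\kappa_n=n-1-1/(\kappa_n-1)$.

\end{document}
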